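\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}

\subjclass[2020]{Primary: 53E10; Secondary: 53C42, 35J60, 35B53.}
\keywords{Fully nonlinear curvature flow, translating soliton, convexity, bowl soliton, $\Delta$-wing, Bernstein theorem.}

\begin{document}

\title[Translating solitons to fully nonlinear flows]
{Classification of translating solitons to fully nonlinear curvature flows in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete translating solitons with positive speed in $\R^3$ for every curvature flow whose speed is smooth, symmetric, strictly monotone and homogeneous of degree one. The speed need not be convex or concave, and no curvature bound or noncollapsing is assumed. Each such soliton is convex, and it is a tilted grim reaper, a $\Delta$-wing or the bowl. It follows that the bowl is the only entire graphical translating soliton.
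\end{abstract}

\maketitle

\section{Introduction}

A family of surfaces $\Sigma_t\subset\R^3$ moves by a curvature flow if its normal velocity is a given function $F=f(\kappa_1,\kappa_2)$ of its principal curvatures. Throughout the paper, $f:\R^2\to\R$ is symmetric and positively homogeneous of degree one, and
\begin{equation}\label{eq:speed}
f\in C^\infty(\R^2\setminus\{0\}),\qquad f_i:=\frac{\partial f}{\partial\kappa_i}>0,\qquad f(0,1)=1.
\end{equation}
The last condition only fixes the unit of length. The mean curvature $H$ is the only linear example. Others are $(H+a|A|)/(1+a)$ for $|a|<1$, and suitably normalized $C^1$-small perturbations of these, which in general are neither convex nor concave. The surfaces $\Sigma+te_3$ move by the flow exactly when
\begin{equation}\label{eq:trans}
F=\langle\nu,e_3\rangle,
\end{equation}
and we then call $\Sigma$ a \emph{translator}. The sign of the second fundamental form $A$ is chosen so that a convex graph has $A\geq0$ with respect to its upward normal $\nu$. Every graphical translator has $F>0$.

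For $F=H$ the complete translators with $F>0$ are known. Spruck and Xiao \cite{SX} showed that they are convex. Wang \cite{Wang} had proved that a convex one is either the rotationally symmetric bowl or a graph over a strip. The examples over strips include the tilted grim reapers
\begin{equation}\label{eq:grim}
G_\alpha:\quad z=-\sec^2\alpha\,\log\cos(x\cos\alpha)+y\tan\alpha,\qquad |x|<\frac{\pi}{2\cos\alpha},
\end{equation}
for $0\le\alpha<\pi/2$. Strictly convex examples, the $\Delta$-wings, were constructed over all strips of width greater than $\pi$ by Bourni, Langford and Tinaglia \cite{BLT} and by Hoffman, Ilmanen, Mart\'in and White \cite{HIMW}, and the latter authors proved that there are no others. In higher dimensions, convexity was established for uniformly 2-convex translators by Spruck and Sun \cite{SS} and for 2-convex ones by Xie and Yu \cite{XY}.

Less is known when $f$ is nonlinear. Andrews \cite{And} found that compact convex surfaces become round without any concavity condition on $f$, and Andrews, Langford and McCoy \cite{ALM} proved convexity estimates for compact surfaces in similar generality. This raises the problem of classifying the translators of these flows, which are their natural models for slowly forming singularities. Rotationally symmetric translators were studied by Rengaswami \cite{Ren}. Torres Santaella \cite{TS1,TS2} extended the convexity theorems of \cite{SX,SS} to classes of convex and of concave speeds. Uniqueness of the bowl was obtained by Bourni and Langford \cite{BL} and by Cogo, Lynch and Vi\v{c}\'anek Mart\'inez \cite{CLV}, under convexity or concavity conditions on $f$ and with a priori estimates or noncollapsing assumed for the solution. Recently Sheng and Zhu \cite{SZ} extended Wang's slab estimate to convex ancient solutions with an elliptic homogeneous speed. To our knowledge, the classification has not been carried out for any nonlinear speed satisfying \eqref{eq:speed}. Our main result does so for all of them.

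\begin{theorem}\label{thm:main}
Let $\Sigma\subset\R^3$ be a complete, connected, immersed, two-sided translator with $F>0$. Then $\Sigma$ is convex. Up to a translation and a rotation about a vertical axis, it is one of the following:
\begin{enumerate}[{i.}]
\item a tilted grim reaper $G_\alpha$, $0\le\alpha<\pi/2$;
\item a $\Delta$-wing, that is, a strictly convex graph over a strip $\{|x|<b\}$ with $b>\pi/2$;
\item the bowl, a rotationally symmetric, strictly convex, entire graph.
\end{enumerate}
Up to translation, there is exactly one bowl, and exactly one $\Delta$-wing over $\{|x|<b\}$ for each $b>\pi/2$.
\end{theorem}

The grim reapers do not depend on $f$, since one of their curvatures vanishes. The other surfaces do, but the range of admissible widths is always the same. Strict monotonicity at $(0,1)$ is used throughout, so the degenerate speeds $\sqrt K$, $K/H$ and $|A|$ are not covered. As a consequence of Theorem \ref{thm:main} we have a Bernstein theorem.

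\begin{corollary}\label{cor:entire}
Up to translation, the bowl is the only translator that is a graph over all of $\R^2$.
\end{corollary}

The starting point is the idea of Spruck and Sun \cite{SS}, which builds on \cite{SX}. They apply the maximum principle to the quotient of (an approximation of) the smallest curvature by a positive function of the same degree. Along an Omori--Yau sequence the gradient terms must tend to zero, and the identity $\nabla H=-A(e_3^T)$ shows that this can only happen where the surface is almost horizontal. We turn this into a pointwise inequality for $q=-\kappa_1/F$. The same identity produces a positive term of order $q^2(1+q)(1-F^2)$. As in \cite{And}, the second derivatives of $f$ only multiply $|\nabla q|^2$, so their sign is irrelevant. The positive term is strong enough for a cutoff argument in the style of Ahlfors and of Cheng and Yau \cite{CY}, and it gives
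\[
\kappa_1\geq -C r^{-1/2}F
\]
at the center of any compact geodesic ball of radius $r\geq1$. This estimate yields convexity, and it also supplies the compactness needed for both uniqueness and existence.

Several later steps adapt arguments known for $F=H$. Lemma \ref{lem:slab} is a quantitative form of Wang's slab estimate (compare \cite{SZ}), and the blow-down in Section \ref{sec:entire} is also Wang's. The description of the Gauss image and the use of Dirichlet problems follow \cite{HIMW}. Proving symmetry by means of the rotational Jacobi field goes back to Brendle \cite{Bre} and Haslhofer \cite{Has}.

In Section \ref{sec:ratio} we derive the differential inequality for $q$, and in Section \ref{sec:convex} we prove convexity. Sections \ref{sec:strip} and \ref{sec:entire} treat uniqueness over strips and over the plane. Section \ref{sec:exist} constructs the bowl and the $\Delta$-wings.

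\section{The quotient of the smallest curvature by the speed}\label{sec:ratio}

By homogeneity there are constants $0<\lambda\le1\le\Lambda$ with $\lambda\le f_i\le\Lambda$. The letters $c$ and $C$ denote positive constants depending only on $f$, unless we say otherwise. We order the curvatures so that $\kappa_1\le\kappa_2$. Monotonicity and Euler's relation give
\begin{equation}\label{eq:compare}
\kappa_2\le F\le\Lambda H\qquad\text{if }\kappa_1\geq0 .
\end{equation}
We regard $F$ also as a smooth function of the nonzero symmetric matrix $A$, with derivatives $F^{ij}$ and $F^{ij,rs}$. On a translator with $F>0$, put
\[
L=F^{ij}\nabla_i\nabla_j+\langle e_3,\nabla\,\cdot\,\rangle,\qquad |A|_F^2=f_1\kappa_1^2+f_2\kappa_2^2 .
\]

\begin{lemma}\label{lem:id}
On a translator with $F>0$ the following hold.
\begin{enumerate}[{i.}]
\item $\nabla F=-A(e_3^T)$ and $|e_3^T|^2=1-F^2$.
\item If $Z$ generates a translation, or a rotation about a vertical axis, then $\phi=\langle Z,\nu\rangle$ satisfies $L\phi+|A|_F^2\phi=0$. In particular $LF=-|A|_F^2F$.
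\item $LA_{kl}=-F^{ij,rs}\nabla_kA_{ij}\nabla_lA_{rs}-|A|_F^2A_{kl}$.
\item If $\Psi$ is a function on an open subset of $\R^3$, then $L\Psi=F^{ij}D_iD_j\Psi+\partial_z\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part i.\ follows by differentiating \eqref{eq:trans}. A normal variation with speed $\phi$ changes $F-\langle\nu,e_3\rangle$ at the rate $L\phi+|A|_F^2\phi$, which gives ii. Simons' identity reads
\[
F^{ij}\nabla_i\nabla_jA_{kl}=\nabla_k\nabla_lF-F^{ij,rs}\nabla_kA_{ij}\nabla_lA_{rs}+F(A^2)_{kl}-|A|_F^2A_{kl},
\]
and i.\ gives $\nabla^2F=-\nabla_{e_3^T}A-FA^2$. This proves iii. Finally, $\nabla_i\nabla_j\Psi=D_iD_j\Psi+A_{ij}D_\nu\Psi$ and $F^{ij}A_{ij}=\langle\nu,e_3\rangle$, which proves iv.
\end{proof}

Define $k:\R\to\R$ by $f(-q,k(q))=1$. Then $k(0)=1$ and $k'=f_1/f_2$. The second derivatives of $f$ are homogeneous of degree $-1$, so
\begin{equation}\label{eq:k}
c(1+q)\le k\le C(1+q),\quad c\le k'\le C,\quad |k''|\le\frac{C}{1+q}\qquad\text{for }q\geq0 .
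\end{equation}
On the translator we set $q=-\kappa_1/F$, so that $(\kappa_1,\kappa_2)=F\cdot(-q,k(q))$. The function $q$ is continuous, and it is smooth away from umbilic points. There are no umbilic points in $\{q\geq0\}$.

\begin{lemma}\label{lem:q}
At a point that is not umbilic, let $\tau_1,\tau_2$ be the principal directions and let $t_i=\langle e_3,\tau_i\rangle$. Then
\begin{equation}\label{eq:Lq}
\begin{split}
Lq={}&\frac{2f_2}{k+q}\Big\{(\nabla_2q-qkt_2)^2+(k'\nabla_1q+qkt_1)^2\Big\}\\
&-2f_1qt_1\nabla_1q+2f_2kt_2\nabla_2q-f_2k''(\nabla_1q)^2 .
\end{split}
\end{equation}
Consequently, in $\{q>0\}$,
\begin{equation}\label{eq:logq}
L\log q\geq c\,q(1+q)(1-F^2)-C\,\frac{1+q}{q}\,|\nabla\log q|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We use the standard formulas
\begin{align*}
F^{ij,rs}B_{ij}B_{rs}&=f_{ij}B_{ii}B_{jj}+2\,\frac{f_2-f_1}{\kappa_2-\kappa_1}B_{12}^2,\\
\nabla_i\nabla_i\kappa_1&=\nabla_i\nabla_iA_{11}-\frac{2(\nabla_iA_{12})^2}{\kappa_2-\kappa_1}.
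\end{align*}
By the Codazzi equations, $\nabla_1A_{12}=\nabla_2\kappa_1$ and $\nabla_2A_{12}=\nabla_1\kappa_2$. Hence Lemma \ref{lem:id} iii.\ gives
\[
L\kappa_1=-|A|_F^2\kappa_1-f_{ij}\nabla_1\kappa_i\nabla_1\kappa_j-\frac{2f_2}{\kappa_2-\kappa_1}\big\{(\nabla_2\kappa_1)^2+(\nabla_1\kappa_2)^2\big\}.
\]
Now $\nabla_1(\kappa_1,\kappa_2)=(-q,k)\nabla_1F+F(-1,k')\nabla_1q$, and the Hessian of $f$ annihilates $(-q,k)$. Differentiating $f(-q,k(q))=1$ twice, we find
\[
f_{ij}\nabla_1\kappa_i\nabla_1\kappa_j=-Ff_2k''(\nabla_1q)^2 .
\]
Substitute $\kappa_1=-qF$ and use $LF=-|A|_F^2F$. The terms containing $|A|_F^2$ cancel, and
\begin{align*}
Lq={}&\frac{2f_2}{k+q}\Big\{(\nabla_2q+q\nabla_2\log F)^2+(k'\nabla_1q+k\nabla_1\log F)^2\Big\}\\
&-2\sum_if_i\nabla_iq\,\nabla_i\log F-f_2k''(\nabla_1q)^2 .
\end{align*}
By Lemma \ref{lem:id} i., $\nabla_1\log F=qt_1$ and $\nabla_2\log F=-kt_2$. This proves \eqref{eq:Lq}.

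The part of \eqref{eq:Lq} that does not contain $\nabla q$ is $2f_2q^2k^2(1-F^2)/(k+q)$. By \eqref{eq:k}, for $q>0$,
\[
Lq\geq c\,q^2(1+q)(1-F^2)-C(1+q)\sqrt{1-F^2}\,|\nabla q|-\frac{C|\nabla q|^2}{1+q}.
\]
Dividing by $q$ and using Young's inequality gives \eqref{eq:logq}.
\end{proof}

\section{Convexity of translators}\label{sec:convex}

The first assertion of Theorem \ref{thm:main} is contained in the following interior estimate.

\begin{theorem}\label{thm:est}
Let $\Sigma$ be a translator with $F>0$, not necessarily complete. If $r\geq1$ and the closed geodesic ball $\overline B_r(P)$ is compact, then
\[
\kappa_1\geq-Cr^{-1/2}F,\qquad |A|\le CF,\qquad|\nabla\log F|\le C\qquad\text{at }P.
\]
\end{theorem}

\begin{proof}
The last two inequalities follow from the first by \eqref{eq:compare}, \eqref{eq:k} and Lemma \ref{lem:id} i. We may assume that $q(P)>0$. The positive term in \eqref{eq:logq} vanishes where $\Sigma$ is horizontal, and we correct this with a factor depending on $F$. Put
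\[
\delta=r^{-1/2},\qquad\varepsilon=c_1\delta,\qquad Q=q\exp(-\varepsilon F),
\]
where $c_1\in(0,1)$ will be chosen depending only on $f$.

\begin{claim}\label{cl:Q}
In $\{q\geq\delta\}$ we have $L\log Q\geq c\delta(1+q)^2-C\delta^{-1}|\nabla\log Q|^2$.
\end{claim}

\begin{proof}
In this set $q/(1+q)\geq\delta/2$ and $|\nabla F|^2\le C(1+q)^2(1-F^2)$. Since $\nabla\log q=\nabla\log Q+\varepsilon\nabla F$,
\[
\frac{1+q}{q}|\nabla\log q|^2\le\frac4\delta|\nabla\log Q|^2+Cc_1^2\,q(1+q)(1-F^2).
\]
Fix $c_1$ so small that the last term is absorbed by half of the positive term in \eqref{eq:logq}. We also have $-\varepsilon LF=\varepsilon|A|_F^2F\geq c\delta(1+q)^2F^3$. The claim follows because $1-F^2+F^3\geq3/4$.
\end{proof}

Let $d$ be the distance from $P$ and let $\eta=r^2-d^2$. The function $\eta Q$ attains a positive maximum over $\overline B_r(P)$ at an interior point $P_0$. Write $q_0=q(P_0)$. If $q_0\le\delta$, then $r^2Q(P)\le r^2\delta$ and we are done. So assume $q_0>\delta$.

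Along a minimizing geodesic from $P$ to $P_0$ we have $\eta\geq\eta(P_0)$. Hence $Q\le Q(P_0)$ and $q\le3q_0$ there, and the Gauss curvature along this geodesic is at least $-C(1+q_0)^2$. By Hessian comparison, with Calabi's trick if $P_0$ is a cut point,
\[
|\nabla\eta|\le2r,\qquad L\eta\geq-Cr(1+q_0)\qquad\text{at }P_0 .
\]
At $P_0$ we also have $\nabla\log Q=-\nabla\eta/\eta$ and $L\log Q\le-L\log\eta$. Claim \ref{cl:Q} therefore gives
\[
c\delta(1+q_0)^2\le\frac{Cr(1+q_0)}{\eta}+\frac{Cr^2}{\delta\eta^2}.
\]
It follows that $\eta(P_0)(1+q_0)\le Cr/\delta$. Thus $r^2Q(P)\le Cr/\delta$, which means that $q(P)\le Cr^{-1/2}$.
\end{proof}

In place of estimates that require concavity, we use the following fact about equations in two variables (\cite{Nir}, \cite[\S12.2]{GT}).

\smallskip
\noindent (N) \emph{If $a^{ij}\phi_{ij}=\psi$ in a planar domain and $(a^{ij})$ is uniformly elliptic, then for some $\sigma>0$ the interior $C^{1,\sigma}$ norm of $\phi$ is bounded in terms of $\sup|\phi|+\sup|\psi|$ and the ellipticity constants. The same holds up to a smooth piece of the boundary on which $\phi=0$.}

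\begin{lemma}\label{lem:cpt}
Let $\Sigma_j$ be translators through the origin with $F>0$. Suppose that $\inf_jF_{\Sigma_j}(0)>0$ and that the geodesic balls $\overline B_{r_j}(0)\subset\Sigma_j$ are compact, where $r_j\to\infty$. Then a subsequence converges smoothly, as pointed immersions, to a complete translator with $F>0$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:est}, on each geodesic ball of fixed radius $|A|$ is bounded above and $F$ is bounded away from zero, uniformly for large $j$. Write $\Sigma_j$ locally as a graph over a tangent plane and differentiate \eqref{eq:trans} once. Then (N) bounds the graph function in $C^{2,\sigma}$. Since $A$ stays away from the zero matrix, Schauder theory bounds all higher derivatives.
\end{proof}

\begin{proposition}\label{prop:convex}
A complete connected translator with $F>0$ is either a tilted grim reaper or the graph of a function $u$ on a convex open set $\Omega\subset\R^2$, with $D^2u>0$ and $u\to+\infty$ at $\partial\Omega$.
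\end{proposition}

\begin{proof}
Letting $r\to\infty$ in Theorem \ref{thm:est} gives $q\le0$. Near a zero of $q$, \eqref{eq:Lq} shows that $Lq\geq-C|\nabla q|$. By the strong maximum principle, either $q\equiv0$ or $q<0$ everywhere.

If $q\equiv0$, then $\Sigma$ is complete and flat, so it is a cylinder over a plane curve \cite{HN}. The curvature of this curve is $F=\langle\nu,e_3\rangle>0$, so it is a grim reaper curve and we obtain \eqref{eq:grim}. If $q<0$, then $\Sigma$ is complete and locally strictly convex, so it bounds a convex body \cite{vH}. Since $\langle\nu,e_3\rangle>0$, it is a graph as stated.
\end{proof}

For the graph of a function $u$ of $X=(x,y)$, equation \eqref{eq:trans} becomes
\begin{equation}\label{eq:graph}
\cF(Du,D^2u):=F\big(\gamma(Du)\,D^2u\,\gamma(Du)\big)=1,\qquad\gamma(p)=(I+p\otimes p)^{-1/2}.
\end{equation}
The operator $\cF$ is locally Lipschitz and locally uniformly elliptic, and it does not involve $u$ itself. So the comparison principle holds on bounded domains.

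\section{Translators over strips}\label{sec:strip}

Let $u:\Omega\to\R$ be a convex solution of \eqref{eq:graph} with complete graph. Let $E=\{z>u\}$ and $\Omega_z=\{u<z\}$. If $\varkappa$ is the curvature of a regular level curve and $T$ is its unit tangent, then $A(T,T)=\varkappa|Du|F$. So \eqref{eq:compare} gives
\begin{equation}\label{eq:level}
\frac1{|Du|}\geq\varkappa .
\end{equation}
In particular, by the coarea formula,
\begin{equation}\label{eq:area}
|\Omega_z|\geq2\pi z\qquad\text{if $\min u=0$ and $\Omega_z$ is bounded.}
\end{equation}

Let $\cD$ be the projection of $E$ to the $(y,z)$-plane. For $(y,z)\in\cD$, let $g(y,z)\in(0,\infty]$ be the length of the corresponding chord of $E$ parallel to the $x$-axis. Then $g$ is concave and nondecreasing in $z$. If $g$ is finite at one point, then it is finite everywhere, and $g=g^++g^-$, where $x=\pm g^\pm(y,z)$ are two smooth sheets of the surface and the functions $g^\pm$ are concave. With $W^2=1+|Dg^\pm|^2$, we have $F=g^\pm_z/W$ and $H\le-\Delta g^\pm/W$ on these sheets. Hence, by \eqref{eq:compare},
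\begin{equation}\label{eq:super}
\Lambda\Delta g+g_z\le0\qquad\text{in }\cD .
\end{equation}

\begin{lemma}\label{lem:slab}
There is $\delta_0>0$, depending only on $f$, with the following property. Suppose that $(0,z)\in\cD$ for all $z>0$, and put
\[
w(z)=g(0,z),\qquad\ell(z)=\sup\{l:(\pm l,z)\in\cD\}.
\]
Suppose that for some $h>0$,
\[
\ell(h)\geq\sqrt h\qquad\text{and}\qquad\eta:=\frac{w(h)}{\sqrt h}+\frac1h\le\delta_0 .
\]
Then $\Omega$ is a strip, its chords parallel to the $x$-axis have length at most $(1+C\eta)\,w(4h)$, and the derivative of $u$ in the direction of the strip is bounded.
\end{lemma}

\begin{proof}
The functions $w$ and $\ell$ are nondecreasing, and $w(2s)\le2w(s)$ by concavity.

\begin{claim}\label{cl:length}
If $w(s)\le\sqrt s\le\ell(s)$, then $\ell(2s)\geq\pi s/(8w(s))$.
\end{claim}

\begin{proof}
We may assume that $\ell(2s)$ is finite and, after a reflection, that it is the right endpoint of $\cD\cap\{z=2s\}$. For $0\le y<\ell(2s)$, concavity gives $g(y,2s)\le2w(2s)\le4w(s)$. So $\Omega_{2s}\cap\{y>0\}$ is bounded and has area at most $4w(s)\ell(2s)$.

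For $s<z<2s$, the arc $\partial\Omega_z\cap\{y>0\}$ has total curvature
\[
\pi+\arctan g_y^+(0,z)+\arctan g_y^-(0,z).
\]
Since $g(\cdot,z)$ is concave and positive on $[0,\sqrt s)$, we have $g_y^++g_y^-\geq-w(z)/\sqrt s\geq-2$ at $(0,z)$. The total curvature is therefore at least $\pi/2$. By \eqref{eq:level} and the coarea formula, the area of $\Omega_{2s}\cap\{y>0\}$ is at least $\pi s/2$.
\end{proof}

\begin{claim}\label{cl:width}
For all $s>0$, $\;w(2s)\geq w(4s)\big(1-C\sqrt s/\ell(s)-\Lambda/s\big)$.
\end{claim}

\begin{proof}
Let $0<l<\ell(s)$. On the rectangle $[-l,l]\times[s,4s]\subset\cD$ consider
\[
\psi=w(4s)\left(1-\frac{y^2+s+2\Lambda(4s-z)}{2l\sqrt s}-\exp\Big(\frac{s-z}{\Lambda}\Big)\right).
\]
Then $\Lambda\Delta\psi+\psi_z=0$. On the bottom and on the two sides, $\psi\le0$. On the top, $\psi\le w(4s)(1-|y|/l)\le g$ by concavity. So $\psi\le g$ by \eqref{eq:super}. Evaluate at $(0,2s)$ and let $l\to\ell(s)$.
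\end{proof}

Let $h_j=2^jh$. We show by induction that $w(h_j)\le8w(h)$ and $\ell(h_j)\geq\sqrt{h_j}$, provided $\delta_0$ is small. Suppose this holds for all indices up to $j$. For $0\le i\le j$, Claim \ref{cl:length} gives
\begin{equation}\label{eq:linear}
\ell(h_{i+1})\geq\frac{\pi h_i}{64\,w(h)}\geq\frac{c\,2^{i/2}}{\eta}\sqrt{h_{i+1}} .
\end{equation}
Claim \ref{cl:width} with $s=h_{i+1}$ then gives $w(h_{i+3})\le(1+C2^{-i/2}\eta)\,w(h_{i+2})$. Multiplying these inequalities,
\[
w(h_{j+3})\le(1+C\eta)\,w(4h)\le8w(h).
\]
Together with \eqref{eq:linear}, this completes the induction.

Thus $\sup w\le(1+C\eta)w(4h)$ and $\ell(z)\to\infty$. The length $\lim_{z\to\infty}g(y,z)$ of the chord of $\Omega$ at $y$ is a positive concave function on all of $\R$, so it is the constant $\sup w$. As $\Omega$ is convex, it is a strip. By \eqref{eq:linear}, $\Omega_{h_j}$ extends a distance at least a fixed multiple of $h_j$ in both directions along the strip. Every supporting affine function of $u$ lies below $u$, so its slope along the strip is bounded by a fixed constant.
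\end{proof}

For the rest of this section $D^2u>0$. Then $Du$ is a diffeomorphism from $\Omega$ onto a convex open set $\Omega^*$, and its inverse $p\mapsto(x(p),y(p))$ is the gradient of the Legendre transform $v$ of $u$ \cite[Theorem 26.5]{Roc}.

\begin{lemma}\label{lem:gauss}
Suppose that $\Omega^*\neq\R^2$. Then after a rotation and a translation,
\[
\Omega=\{|x|<b\},\qquad\Omega^*=\{|p_2|<\tan\alpha\},\qquad b=\frac{\pi}{2\cos\alpha},
\]
for some $\alpha\in(0,\pi/2)$. The function $x(p)$ extends continuously to $\overline{\Omega^*}$, with
\begin{equation}\label{eq:bdry}
x(p)=\sec\alpha\,\arctan(p_1\cos\alpha)\qquad\text{on }\partial\Omega^*,
\end{equation}
and $x(p)\to\pm b$ as $p_1\to\pm\infty$, uniformly in $p_2$.
\end{lemma}

\begin{proof}
Let $Du(X_j)\to p\in\partial\Omega^*$ and $P_j=(X_j,u(X_j))$. By Lemma \ref{lem:cpt}, a subsequence of $\Sigma-P_j$ converges to a complete translator with $F>0$. The points $P_j$ diverge in $\Sigma$, so the gradient image of the limit lies in $\partial\Omega^*$, which has empty interior. By Proposition \ref{prop:convex} the limit is a tilted grim reaper. Rotate so that it is a translate of $G_\alpha$, and let $b=\pi/(2\cos\alpha)$.

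Fix a large $h$ and place the origin just above this grim reaper. For large $j$, the surface $\Sigma-P_j$ satisfies $\ell(h)\geq\sqrt h$ and $w(h)\le w(4h)\le2b$. By Lemma \ref{lem:slab}, $\Omega$ is a strip whose chords parallel to the $x$-axis have length at most $2b(1+Cb/\sqrt h)$. Since $h$ is arbitrary, their length is at most $2b$. On the other hand, translates of $\Omega$ contain each compact subset of $\{|x|<b\}$. So after a translation $\Omega=\{|x|<b\}$, and $u_y$ is bounded by Lemma \ref{lem:slab}.

This argument applies to every $p\in\partial\Omega^*$ and every subsequence. Each limiting grim reaper therefore occupies the full strip. Comparing with \eqref{eq:grim}, we get $p_2=\pm\tan\alpha$, and the $x$-coordinate of $X_j$ converges to the value in \eqref{eq:bdry}. Since $\Omega^*$ is open and convex and $p_2$ is bounded on it, it must be the region between these two lines. In particular $\alpha>0$.

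For fixed $|p_2|<\tan\alpha$, the function $x(p)=v_{p_1}$ is increasing in $p_1$. It tends to $\pm b$ as $p_1\to\pm\infty$, because $v(p)\geq p\cdot X-u(X)$ for every $X\in\Omega$. The same is true for $|p_2|=\tan\alpha$ by \eqref{eq:bdry}. Dini's theorem gives uniformity.
\end{proof}

\begin{proposition}\label{prop:wing}
Let $u$ and $\tilde u$ be as in Lemma \ref{lem:gauss}, with the same strip $\Omega$. Then their graphs differ by a translation.
\end{proposition}

\begin{proof}
The Legendre transforms $v$ and $\tilde v$ have the same domain $\Omega^*$, and both solve
\[
F\big(\gamma(p)(D^2v)^{-1}\gamma(p)\big)=1 .
\]
The left side is strictly decreasing in $D^2v>0$. So $\psi=v-\tilde v$ solves an elliptic equation $a^{ij}\psi_{ij}=0$ with smooth coefficients. Divide by $a^{22}$ and differentiate in $p_1$. We find that $\phi=\psi_1=x-\tilde x$ satisfies
\[
\Big(\frac{a^{11}}{a^{22}}\phi_1+\frac{2a^{12}}{a^{22}}\phi_2\Big)_1+\phi_{22}=0 .
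\]
By Lemma \ref{lem:gauss}, $\phi$ tends to zero at $\partial\Omega^*$ and at infinity. The maximum principle gives $\phi\equiv0$. Then $\psi_{22}=0$, so $\psi$ is affine. Adding an affine function to $v$ translates the graph of $u$.
\end{proof}

\section{Entire translators}\label{sec:entire}

\begin{theorem}\label{thm:bowl}
Let $u$ be a solution of \eqref{eq:graph} with complete graph, $D^2u>0$ and $\Omega^*=\R^2$. Then $\Omega=\R^2$, and $u$ is rotationally symmetric about its minimum point.
\end{theorem}

\begin{proof}
Translate so that $u(0)=0$ and $Du(0)=0$. The sets $\Omega_z$ are then bounded.

\begin{claim}\label{cl:quad}
We have $\Omega=\R^2$, and $c|X|^2\le u\le C|X|^2$ for large $|X|$.
\end{claim}

\begin{proof}
Let $h$ be large, and suppose that $\Omega_{2h}$ has width at most $\frac12\delta_0\sqrt h$ in some direction, which we take to be the $x$-direction. By \eqref{eq:area}, the projection of $\Omega_h$ to the $y$-axis has length at least $4\pi\sqrt h/\delta_0$. Let $y_0$ be its midpoint. Lemma \ref{lem:slab} applies with the origin moved to $(y,z)=(y_0,h)$, and it contradicts $\Omega^*=\R^2$. So for large $z$, the width of $\Omega_z$ is at least $c\sqrt z$ in every direction.

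If $d$ is the diameter of $\Omega_z$, it follows that $|\Omega_z|\geq c\,d\sqrt z$. The integral of $H$ over a smooth part of the boundary of a convex body is at most $4\pi$ times the diameter of the body \cite[\S4.2]{Sch}. Applied to the part of $\overline E$ below height $z$, this gives
\[
|\Omega_z|=\int_{\Sigma\cap\{x_3<z\}}F\le\Lambda\int_{\Sigma\cap\{x_3<z\}}H\le C(z+d).
\]
Hence $d\le C\sqrt z$ for large $z$.

Now let $s(\theta,z)$ be the support function of $\Omega_z$. Then $s_z=1/|Du|$ and $s_{\theta\theta}+s=1/\varkappa$, so $s_z(s_{\theta\theta}+s)\geq1$ by \eqref{eq:level}. Put $m(\theta)=s(\theta,2h)-s(\theta,h)>0$. The Cauchy--Schwarz inequality in $z$ gives
\[
\int_0^{2\pi}\frac{d\theta}{m}\le\frac1{h^2}\int_h^{2h}\operatorname{Length}(\partial\Omega_z)\,dz\le\frac{C}{\sqrt h}.
\]
The function $m$ has Lipschitz constant at most $C\sqrt h$. So the integral on the left is at least $c\,h^{-1/2}\log(1+C\sqrt h/\min m)$, and therefore $\min m\geq c\sqrt h$. Thus $\Omega_{2h}$ contains the disk of radius $c\sqrt h$ about the origin.
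\end{proof}

\begin{claim}\label{cl:asym}
Let $\theta$ be the polar angle, let $e_\theta$ be the unit angular vector, and let $\mu=f_1(0,1)>0$. As $z\to\infty$ on $\Sigma$,
\begin{gather*}
Du=X+o(|X|),\qquad |X|\sim\sqrt{2z},\qquad F\sim(2z)^{-1/2},\qquad|A|_F^2\sim(2z)^{-1},\\
(F^{ij})=e_\theta\otimes e_\theta+\mu\,e_3\otimes e_3+o(1).
\end{gather*}
\end{claim}

\begin{proof}
Let $R_j\to\infty$. By Claim \ref{cl:quad}, a subsequence of $R_j^{-2}u(R_jX)$ converges locally uniformly to a convex function $U$ with $c|X|^2\le U\le C|X|^2$. For $p\neq0$, the matrix $\gamma(Rp)$ converges to the projection onto $p^\perp$ as $R\to\infty$. Since $f(0,1)=1$, the function $U$ is a viscosity solution of
\[
|DU|\operatorname{div}\frac{DU}{|DU|}=1\qquad\text{in }\R^2\setminus\{0\}.
\]
Hence the convex curves $\{U=-t\}$, $t<0$, form an ancient solution of the curve shortening flow \cite{ES}. By \cite{DHS}, a compact convex ancient solution is a shrinking circle or an Angenent oval. The ovals stay in a strip, whereas our curves sweep out the plane. So $U=|X|^2/2$. Gradients of convex functions converge along with the functions when the limit is $C^1$. This proves the first three statements.

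On a geodesic ball of fixed radius about $P$, we now have $F/F(P)\to1$ uniformly as $P\to\infty$. By Lemma \ref{lem:id} ii., Theorem \ref{thm:est} and (N), the functions $F/F(P)$ are uniformly bounded in $C^{1,\sigma}$ on such balls. Therefore $|\nabla F|=o(F)$, that is, $|A(e_3^T)|=o(F)$. As $e_3^T\to e_3$ and $f(0,1)=1$, it follows that $A/F=e_\theta\otimes e_\theta+o(1)$. The last two statements follow, because $f_2(0,1)=1$.
\end{proof}

We call $\phi$ a Jacobi field if $L\phi+|A|_F^2\phi=0$. For $h>0$ we use $\theta$ and $t=z/h$ as coordinates on $\Sigma\setminus\{0\}$.

\begin{claim}\label{cl:heat}
Let $h_j\to\infty$. Let $\phi_j$ be Jacobi fields that, in the coordinates $(\theta,z/h_j)$, are uniformly bounded on compact subsets of $S^1\times(0,1)$. Then a subsequence converges locally uniformly to a solution of
\begin{equation}\label{eq:heat}
2t\phi_t+\phi_{\theta\theta}+\phi=0 .
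\end{equation}
\end{claim}

\begin{proof}
By Lemma \ref{lem:id} iv.\ and Claim \ref{cl:asym}, a Jacobi field satisfies
\begin{multline}\label{eq:perturb}
\phi_t+\frac{\phi_{\theta\theta}+\phi}{2t}+\frac\mu h\phi_{tt}\\
=o(1)\Big(|\phi|+|\phi_\theta|+|\phi_{\theta\theta}|+h^{-1/2}|\phi_{\theta t}|+h^{-1}|\phi_{tt}|\Big)
\end{multline}
as $h\to\infty$, locally uniformly in $t>0$. For constant $a>0$, the symbol of $\partial_t+a\partial_\theta^2+\mu h^{-1}\partial_t^2$ has squared modulus $\xi^2+(am^2+\mu\xi^2/h)^2$. So for compactly supported $\phi$, Plancherel's theorem gives
\[
\|\phi_t\|+\|\phi_{\theta\theta}\|+h^{-1/2}\|\phi_{\theta t}\|+h^{-1}\|\phi_{tt}\|\le C(a)\,\big\|\phi_t+a\phi_{\theta\theta}+\mu h^{-1}\phi_{tt}\big\|
\]
in $L^2$, with a constant independent of $h$. Freeze the coefficient $1/(2t)$ on short intervals, cut off in $t$, and absorb the lower order terms by interpolation, as in the usual interior $W^{2,2}$ estimate. For large $j$, the right side of \eqref{eq:perturb} is absorbed as well. Thus the four norms on the left are bounded for $\phi_j$ on compact sets.

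The bounds on $\partial_t\phi_j$ and $\partial_\theta^2\phi_j$ show that $\phi_j$ is locally bounded in $L^\infty_tH^1_\theta$ and in $C^{1/2}_tL^2_\theta$. So the sequence is locally precompact in $C^0$. In \eqref{eq:perturb}, the right side tends to zero in $L^2_{\rm loc}$, and $h_j^{-1}\partial_t^2\phi_j\to0$ in the sense of distributions. Hence any limit solves \eqref{eq:heat}.
\end{proof}

Now let $\phi=F\cdot(yu_x-xu_y)$ be the Jacobi field of rotation about the $z$-axis, and define
\[
\omega(h)=\min_{a\in\R^3}\ \max_{\Sigma\cap\{z\le h\}}\frac{|\phi-\langle a,\nu\rangle|}{F}.
\]
Claim \ref{cl:asym} gives $\omega(h)=o(h)$. The quotient of a Jacobi field by $F$ solves an elliptic equation with no zeroth order term, so the inner maximum is attained on $\{z=h\}$.

\begin{claim}\label{cl:decay}
There is $M>1$ such that $\omega(h/M)\le\omega(h)/M$ for all large $h$.
\end{claim}

\begin{proof}
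Choose $C_0$ such that $\sum_{|m|\geq2}t^{m^2/2}\le C_0t^2$ for $0<t\le1/2$, and fix $M>\max(C_0,2)$. Suppose that the inequality fails along a sequence $h_j\to\infty$. Let $a_j$ realize $\omega(h_j)>0$, and put
\[
\phi_j=\frac{\sqrt{2h_j}}{\omega(h_j)}\big(\phi-\langle a_j,\nu\rangle\big).
\]
For $t\le1$ we have $|\phi_j|\le\sqrt{2h_j}\,F$, and the right side tends to $t^{-1/2}$. By Claim \ref{cl:heat}, a subsequence converges to
\[
\phi_\infty=\sum_{m\in\mathbb Z}c_m\,t^{(m^2-1)/2}e^{im\theta},\qquad|c_m|\le1 .
\]
The components of $\nu$ satisfy $\sqrt{2h_j}\,\nu_3\to t^{-1/2}$, $\nu_1\to-\cos\theta$ and $\nu_2\to-\sin\theta$. So the terms with $|m|\le1$ form the limit of Jacobi fields $\langle a_j',\nu\rangle$. Subtracting these and evaluating at $t=1/M$, we obtain
\[
\limsup_{j\to\infty}\frac{\omega(h_j/M)}{\omega(h_j)}\le\frac{C_0}{M^2}<\frac1M ,
\]
a contradiction.
\end{proof}

By Claim \ref{cl:decay}, $\omega(h)/h\le\omega(M^jh)/(M^jh)\to0$ for all large $h$. So on each large sublevel set,
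\[
yu_x-xu_y=a_3-a_1u_x-a_2u_y
\]
for some $a\in\R^3$. The left side vanishes to second order at the origin, and $D^2u(0)>0$. Hence $a=0$, and $u$ is rotationally symmetric.
\end{proof}

\section{Existence of the bowl and the $\Delta$-wings}\label{sec:exist}

\begin{lemma}\label{lem:dir}
On each ellipse $\{x^2/s^2+y^2/a^2\le1\}$, equation \eqref{eq:graph} has a unique smooth solution $u_{s,a}$ with zero boundary values. It depends continuously on $(s,a)$, it is even in $x$ and in $y$, and it is nondecreasing in $x$ for $x\geq0$.
\end{lemma}

\begin{proof}
We use the continuity method. First take $f=H$ and raise the right side of \eqref{eq:graph} from $0$ to $1$. Then keep the right side equal to $1$ and pass through the speeds $(1-\tau)H+\tau f$, $0\le\tau\le1$, all of which satisfy \eqref{eq:speed}. At every solution along this path the operator is smooth, and its linearization has no zeroth order term. So the set of solvable parameters is open, and it remains to prove a priori estimates.

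The zero function is a supersolution. By \eqref{eq:compare}, $N(x^2/s^2+y^2/a^2-1)$ is a subsolution once $2N\geq\max(s,a)^2$. This bounds $u$, and it bounds $Du$ on the boundary. Since $u_x$ and $u_y$ solve the linearized equation, $Du$ is bounded everywhere. By Euler's relation the equation can now be written as a uniformly elliptic linear equation with bounded right side, so (N) bounds $u$ in $C^{1,\sigma}$.

A bound on $D^2u$ implies a local $C^{2,\sigma}$ bound up to the boundary. In the interior we apply (N) to $u_x$ and $u_y$. Near the boundary we apply it to a tangential derivative of $u$, and we recover the remaining second derivative from the equation.

Suppose, then, that $N_j=\max|D^2u_j|=|D^2u_j(X_j)|\to\infty$ along a sequence of solutions. The functions $N_j\big(u_j(X_j+Y/N_j)-u_j(X_j)\big)$ have bounded gradient, and their Hessians have norm at most one, with equality at $Y=0$. They solve the same equations with the right side divided by $N_j$, so their Hessians are uniformly H\"older continuous near $Y=0$. But by the $C^{1,\sigma}$ bound, the oscillation of their gradients on $\{|Y|\le1\}$ tends to zero. This is a contradiction. So $u$ is bounded in $C^{2,\sigma}$, and Schauder theory completes the proof of existence.

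Uniqueness follows from the comparison principle. It implies evenness and, together with the estimates, continuous dependence. Finally, $u_x\geq0$ on the boundary of the half ellipse $\{x>0\}$, and hence inside it.
\end{proof}

By uniqueness, the functions $u_{a,a}$ are radial, and any two of them differ by a constant on their common domain. They therefore define an entire radial solution $\beta$ with $\beta(0)=0$, and every entire radial solution differs from $\beta$ by a constant. By Proposition \ref{prop:convex}, $\beta$ is strictly convex. Its graph is the bowl.

\begin{proposition}\label{prop:exist}
For each $b>\pi/2$ there is a complete strictly convex translator over $\{|x|<b\}$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:depth}
u_{s,a}(0,0)\to-\infty\qquad\text{as }a\to\infty,\text{ uniformly in }s\geq b .
\end{equation}
Fix $N>0$ and $\pi/(2b)<\rho<1$, and let
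\[
\bar u=-\rho^{-1}\log\cos(\rho x)+\varepsilon y^2-N,\qquad|x|<\frac{\pi}{2\rho}.
\]
On the compact set $\{\bar u\le0\}$, $\cF(D\bar u,D^2\bar u)$ tends uniformly to $\rho$ as $\varepsilon\to0$. Fix $\varepsilon$ so that it is less than $1$. For large $a$ this set lies inside the ellipse, and comparison gives $u_{s,a}(0,0)\le-N$. This proves \eqref{eq:depth}.

Now fix $h>\beta(b,0)$, and for large $a$ consider
\[
\Phi(s)=u_{s,a}(b,0)-u_{s,a}(0,0),\qquad b\le s\le a .
\]
We have $\Phi(b)>h$ by \eqref{eq:depth}, and $\Phi(a)=\beta(b,0)<h$. Choose $s=s(a)$ with $\Phi(s)=h$, and translate the graph vertically so that it passes through the origin. It is horizontal there, and the height of its boundary tends to infinity with $a$.

By Lemma \ref{lem:cpt} and Proposition \ref{prop:convex}, a subsequence converges to the complete graph of a convex solution $u^h$ that is even in $x$ and $y$, with $u^h(0)=0$. By monotonicity in $x$, the approximating functions are at most $h$ on $[0,b]\times\{0\}$. So this segment lies in the domain of $u^h$, and $u^h(b,0)=h$. No even grim reaper has this property, because $b>\pi/2$. Hence $u^h$ is strictly convex.

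Let $w^h$ and $\ell^h$ be the functions of Lemma \ref{lem:slab} for $u^h$. Then $w^h(h)=2b$. For $z\le h$, evenness gives $\Omega_z\subset\{|x|<b\}$, so $\ell^h(z)\geq\pi z/(2b)$ by \eqref{eq:area}. Lemma \ref{lem:slab} therefore applies at every height $z$ with $z_0(b)\le z\le h/4$, and
\[
\frac{2b}{1+Cb/\sqrt z}\le w^h(4z)\le2b .
\]

Let $h\to\infty$ and use Lemma \ref{lem:cpt} again. We obtain an even convex solution $u$, with complete graph and $Du(0)=0$, that satisfies the same inequalities for all $z\geq z_0(b)$. Its domain therefore lies in $\{|x|<b\}$ and contains $(-b,b)\times\{0\}$. The only tilted grim reaper with a horizontal tangent plane is $G_0$, which has width $\pi<2b$. So $u$ is strictly convex. By Theorem \ref{thm:bowl} and Lemma \ref{lem:gauss} its domain is a strip, which must be $\{|x|<b\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:entire}]
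By Proposition \ref{prop:convex}, $\Sigma$ is a tilted grim reaper or a strictly convex graph. Consider the second case. If $\Omega^*=\R^2$, then $\Sigma$ is a translate of the bowl by Theorem \ref{thm:bowl}. Otherwise, by Lemma \ref{lem:gauss}, it is a graph over a strip of width $2b>\pi$, and Proposition \ref{prop:wing} shows that the strip determines it up to translation. The bowl was constructed above, and the $\Delta$-wings in Proposition \ref{prop:exist}. Finally, an entire graphical translator is complete and has $F>0$, and the bowl is the only entire graph on the list.
\end{proof}

\end{document}
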